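\documentclass{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
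\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\title[Shear-induced chaos in every dimension]{Shear-induced chaos under weak
random forcing\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Shear-induced chaos, Lyapunov exponent, degenerate Hopf bifurcation,
KAM tori, Langevin dynamics}


\begin{abstract}
We prove that twist converts weak random forcing into observable chaos, in every
dimension and with no regularity assumption on the law of the forcing. Suppose
that a weakly damped system spends a positive fraction of its time on a family
of tori with twist $\sigma$, and that forcing of variance $\ve$ acts on this
twist. Then the top Lyapunov exponent is at least $c(\sigma^2\ve)^{1/3}$. The
order is optimal. The tori may form a Cantor family, and the dynamics between
them is arbitrary. We apply the result to degenerate Hopf bifurcations, where it
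locates the onset of chaos up to a constant factor, to networks of Hopf
oscillators, and to the Langevin dynamics of Hamiltonian systems with KAM tori.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Twist, the dependence of frequency on amplitude, is expected to make any weakly
stable motion chaotic once that motion is forced. Wang and Young~\cite{WY03}
confirmed this for periodically-kicked limit cycles and Hopf bifurcations.
Ott~\cite{Ott} confirmed it for the spiral sink at a degenerate Hopf
bifurcation, and he put forward the view that the mechanism does not depend on
the type of forcing. Both papers use rank one theory~\cite{WY01,WY08}, so the
kicks must be separated by long periods of relaxation. The computations of Lin
and Young~\cite{LinY} indicate that the same mechanism works for Poisson kicks
and for white noise. We prove a general theorem of this kind for random forcing.

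The rigorous results on random forcing that we know fall into three groups. For
planar systems driven by white noise, the exponent is an integral that can be
analyzed directly. Baxendale and Goukasian~\cite{BG} treat Hamiltonian systems
with one degree of freedom, Engel, Lamb, and Rasmussen~\cite{ELR} treat a linear
shear flow, and Chemnitz and Engel~\cite{CE} and Baxendale~\cite{Bax24} treat
the Hopf normal form. For planar maps that already expand strongly on most of
the phase space, Blumenthal, Xue, and Young~\cite{BXY} obtain large exponents
from small noise. Finally, there are arguments by rigidity. These give
positivity for conservative random maps; see~\cite{DDG} for a recent example.
Bedrossian, Blumenthal, and Punshon-Smith~\cite{BBPS} extend them to weakly
damped diffusions in any dimension. For a class of fluid models with noise of
variance $\ve$ and a hypoelliptic projective process, they prove that the top
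exponent satisfies $\lambda/\ve\to\infty$.

The expected size of the exponent is much larger than $\ve$. Lam and
Kurchan~\cite{LK} predict $\lambda\asymp\ve^{1/3}$ for integrable systems with
any number of degrees of freedom. To our knowledge, no lower bound of this order
has been proved for general systems with several degrees of freedom, or for
systems that are integrable only on a Cantor set.

Theorem~\ref{t:main} supplies this bound. Write $\sigma$ for the strength of the
twist and set $\ka=(\sigma^2\ve)^{1/3}$. The theorem gives $\lambda\geqs c\ka$
under a nondegeneracy condition on two matrices. It needs no density for the
forcing, no hypoellipticity, and no description of the dynamics away from the
tori. The proof has four steps.
\begin{enumerate}[(1)]
\item Carry a complete flag of tangent subspaces along the orbit. The rate at
which the point and its flag can store information about the forcing is bounded
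in terms of the Lyapunov exponent and the damping.
\item Near the tori, magnify the action components of tangent vectors by
$\sigma/\ka$. The derivative becomes the identity plus two small nilpotent
matrices, one from the forcing and one from the twist.
\item If the exponent and the damping are $o(\ka)$, then the flag cannot record
the forcing. In the limit it is therefore fixed by the first matrix.
Stationarity then shows that it is fixed by the second.
\item The nondegeneracy condition says that no flag is fixed by both.
\end{enumerate}
Step~(1) is a version of the entropy inequalities of Furstenberg~\cite{Fur},
Ledrappier~\cite{Led}, and Baxendale~\cite{Bax89}, and it is a discrete relative
of the Fisher information identity in~\cite{BBPS}. The scaling in step~(2) is
that of Pinsky and Wihstutz~\cite{PW}, which is also used in~\cite{BG}. The new
point is that the inequality can be localized to the tori and applied in the
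magnified frame. This yields the optimal rate from local information alone.

The argument uses the independence of successive kicks. It does not settle the
existence of global strange attractors for purely periodic kicks with a fixed
relaxation time. Our constants depend on the dimension.

Section~\ref{s:results} states the results for oscillators and for Langevin
dynamics. Section~\ref{s:info} proves the information inequality.
Section~\ref{s:theory} states and proves the general theorem, and
Section~\ref{s:proofs} derives the results of Section~\ref{s:results} from it.

\section{Randomly forced oscillators}\label{s:results}

Throughout, $A_t$ denotes the derivative of the state at time $t$ with respect
to the initial state, with the forcing held fixed. We set
\[
\lambda=\limsup_{t\to\infty}\frac1t\log\|A_t\|.
\]
In the first two theorems the kicks $\zeta_1,\zeta_2,\dots$ are independent and
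identically distributed, bounded, and of mean zero. They may take just two
values. `Almost surely' means for Lebesgue almost every initial point and almost
every sequence of kicks.

The reduced normal form for the degenerate Hopf bifurcation~\cite[(5.1)]{Ott}
reads, in complex notation and with constant coefficients,
\begin{equation}\label{e:hopf}
\dot z=\bigl(-\mu+i(\omega+\gamma\mu+\beta|z|^2)\bigr)z.
\end{equation}
At each integer time we apply a kick $z\mapsto z+a\zeta_t$, where $a>0$ and
$\zeta_t\in\CC$ is not identically zero.

\begin{theorem}\label{t:hopf}
Assume $\beta\neq0$ and $\omega\notin\pi\ZZ$. There exists $K$, depending only
on $\omega$, $\gamma$, and the law of the kicks, such that the following hold
almost surely for $0<\mu\leqs1$.
\begin{enumerate}[(1)]
\item If $|\beta|a^2\leqs\mu^2/K$, then $\lambda\leqs-\mu/2$.
\item If $K\mu^2\leqs|\beta|a^2\leqs\mu$, then
\[
K^{-1}(\beta^2a^4/\mu)^{1/3}\leqs\lambda\leqs K(\beta^2a^4/\mu)^{1/3}.
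\]
\end{enumerate}
\end{theorem}

Thus chaos sets in at kicks of order $\mu$, applied once per unit time. The
periodic kicks in~\cite{Ott} are much larger than $\mu^{1/2}$, and they are
separated by times of order $\mu^{-1}\log\mu^{-1}$.

The lower bound holds for any finite network. On $\CC^m$ consider
\begin{equation}\label{e:net}
\dot z_j=i\bigl(\omega_j+\sigma\beta_j|z_j|^2\bigr)z_j+\mu X_j(z),
\qquad 1\leqs j\leqs m,
\end{equation}
with kicks $z\mapsto z+\sqrt\mu\,\zeta_t$ at integer times. The smooth vector
field $X$ contains the damping and the coupling. We assume that $DX$ grows at
most polynomially and that $\re\langle X(z),z\rangle\leqs C_0-c_0|z|^2$ for some
$c_0>0$. The uncoupled oscillators may have sinks or limit cycles.

\begin{theorem}\label{t:net}
Assume that $\beta_1\neq0$, that $\omega_1\notin\pi\ZZ$, and that no coordinate
of $\zeta_t$ is identically zero. There exist $K,c>0$ such that if
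$0<K\mu\leqs\sigma\leqs1$, then $\lambda\geqs c(\sigma^2\mu)^{1/3}$ almost
surely.
\end{theorem}

Our third application concerns systems that need not be integrable. Let
$H(q,p)=\frac12|p|^2+V(q)$ on $\RR^{2m}$. We assume that $V\geqs0$ is smooth,
that $|\nabla V|+|\nabla^2V|\leqs C(1+V)$, and that $(1+V)e^{-V}$ is integrable.
Couple the particles in a nonempty set $J\subset\{1,\dots,m\}$ to a heat bath:
\begin{equation}\label{e:lang}
dq=p\,dt,\qquad dp=-\nabla V(q)\,dt-\ve\Pi p\,dt+\sqrt{2\ve}\,\Pi\,dW.
\end{equation}
Here $\Pi$ is the projection onto the coordinates in $J$. The Gibbs measure,
with density proportional to $e^{-H}$, is stationary. For initial data with this
law, set $\lambda(\ve)=\lim_{t\to\infty}\frac1t\EE\log\|A_t\|$. When the process
is ergodic, as it is if $J=\{1,\dots,m\}$, this is the almost sure exponent. Let
$\TT=\RR/2\pi\ZZ$. We make two assumptions.

\begin{enumerate}[\bfseries (H1)]
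\item \textbf{(Tori)} On some open set there are smooth symplectic coordinates
$(\theta,I)\in\TT^m\times U$ in which $H=h(I)+R(\theta,I)$. The function $R$
vanishes to infinite order on $\TT^m\times\cK$, where $\cK\subset U$ is compact
and has positive measure. For $I\in\cK$ the entries of $\nabla h(I)$ are
rationally independent.
\item \textbf{(Twist)} For $I\in\cK$, the quadratic form $D^2h(I)$ does not
vanish identically on the span of the Fourier modes $\ell\in\ZZ^m$ that occur in
the functions $q_j(\cdot,I)$, $j\in J$.
\end{enumerate}

\begin{theorem}\label{t:lang}
If (H1) and (H2) hold, then there exists $c>0$ such that
$\lambda(\ve)\geqs c\,\ve^{1/3}$ for all sufficiently small $\ve>0$. If
$J=\{1,\dots,m\}$, then (H2) just says that $D^2h\neq0$ on $\cK$.
\end{theorem}

\begin{remark}
P\"oschel's form of the KAM theorem~\cite{Pos} gives (H1), with $D^2h$
invertible, near any minimum of $V$ at which the Birkhoff normal form of order
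four is integrable and nondegenerate. Rink~\cite{Rink} verifies this for the
quartic Fermi--Pasta--Ulam chain with fixed ends. Every normal mode of that
chain moves the first particle, so (H2) holds on small tori with $J=\{1\}$.
A chain of any length is therefore chaotic when one end is weakly coupled to a
heat bath.
\end{remark}

\section{Storing information about the forcing}\label{s:info}

\subsection{The general inequality}

Let $M$ be a Riemannian manifold of dimension $d\geqs2$, not necessarily
compact. Let $(E,\PP)$ be a standard probability space. Let
$\{f_\zeta:\zeta\in E\}$ be a measurable family of injective $C^1$ maps
$M\to M$ with invertible derivatives. Take independent samples
$\zeta_1,\zeta_2,\dots$ from $\PP$ and an independent point $x_0$ with density
$\varrho_0$. Set
\[
x_t=f_{\zeta_t}(x_{t-1}),\qquad
A_t=D(f_{\zeta_t}\circ\dots\circ f_{\zeta_1})(x_0).
\]
A \emph{flag} at $x$ is a chain $F^1\subset\dots\subset F^{d-1}$ of subspaces of
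$T_xM$ with $\dim F^j=j$. Choose a flag $F_0$ at $x_0$ from the
rotation-invariant probability measure, independently of the forcing, and let
$\hat x_t=(x_t,A_tF_0)$.

We write $\Inf(Y;Y')$ for the mutual information of two random variables. It is
the relative entropy of their joint law with respect to the product of their
laws. Given a probability density $\varrho_*$ on $M$ and a time $N$, define
\[
b_N=\EE\log\frac{\varrho_0(x_0)}{\varrho_*(x_N)}.
\]

\begin{proposition}\label{p:info}
Suppose that $\log\varrho_0(x_0)$, $\log\varrho_*(x_N)$, and
$\log\|A_N^{\pm1}\|$ are integrable. Then
\begin{align}
\sum_{t=1}^N\Inf(\zeta_t;x_t)&\leqs b_N-\EE\log|\det A_N|,\label{e:base}\\
\sum_{t=1}^N\Inf(\zeta_t;\hat x_t)&\leqs
b_N-d\,\EE\log|\det A_N|+d(d-1)\,\EE\log\|A_N\|.\label{e:flag}
\end{align}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:info}]
We prove~\eqref{e:flag}. The same argument without the flags
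gives~\eqref{e:base}. By the chain rule for mutual information,
\[
\Inf(\zeta_1,\dots,\zeta_N;\hat x_N)
=\sum_{t=1}^N\Inf(\zeta_t;\hat x_N\mid\zeta_{t+1},\dots,\zeta_N).
\]
Given $\zeta_{t+1},\dots,\zeta_N$, the points $\hat x_t$ and $\hat x_N$
determine one another, because the maps are injective. The pair
$(\zeta_t,\hat x_t)$ is independent of these later samples. So the $t$-th term
equals $\Inf(\zeta_t;\hat x_t)$.

Give the flag bundle the product of the volume and the rotation-invariant
probability measures on the fibers. A linear isomorphism $A$ acts on flags with
Jacobian
\[
|\det A|^{d-1}\prod_{j=1}^{d-1}|\det(A|_{F^j})|^{-2}
\]
at $F$. Indeed, in orthonormal bases adapted to $F$ and $AF$ the matrix of $A$
is triangular, with diagonal entries $a_1,\dots,a_d$ say, and both expressions
equal $\prod_{i>j}|a_i/a_j|$. The Jacobian $\mathcal J$ of
$\hat x_0\mapsto\hat x_N$ has one more factor $|\det A_N|$. Hence
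\[
-\log\mathcal J\leqs d(d-1)\log\|A_N\|-d\log|\det A_N|.
\]
Given the forcing, the density of $\hat x_N$ at the point reached is
$\varrho_0(x_0)/\mathcal J$. Mutual information is at most the mean relative
entropy of the conditional law with respect to any fixed probability measure.
Using the measure with density $\varrho_*$, we obtain
\[
\Inf(\zeta_1,\dots,\zeta_N;\hat x_N)
\leqs\EE\log\frac{\varrho_0(x_0)}{\mathcal J\,\varrho_*(x_N)}.\qedhere
\]
\end{proof}

We use the proposition through Pinsker's inequality. Let $Y_t$ be $x_t$ or
$\hat x_t$. If $\varphi$ and $\psi$ are bounded and measurable and
$\EE\varphi(\zeta)=0$, then Pinsker's inequality and the Cauchy--Schwarz
inequality give
\begin{equation}\label{e:pinsker}
\Bigl|\frac1N\sum_{t=1}^N\EE\,\varphi(\zeta_t)\psi(Y_t)\Bigr|
\leqs\|\varphi\|_\infty\|\psi\|_\infty
\Bigl(\frac2N\sum_{t=1}^N\Inf(\zeta_t;Y_t)\Bigr)^{1/2}.
\end{equation}

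\subsection{Nilpotent matrices acting on flags}

Let $\FF$ be the manifold of flags in $\RR^d$. For a matrix $Q$, let $\cL_Q$ be
the vector field on $\FF$ that generates the flow $F\mapsto e^{sQ}F$. It is
linear in $Q$. It vanishes at $F$ exactly when $Q$ \emph{preserves} $F$, that
is, when $QF^j\subset F^j$ for all $j$.

\begin{lemma}\label{l:nil}
Let $\mathcal Y$ be a compact metric space and let $y\mapsto Q(y)$ be a
continuous family of nilpotent matrices. Let $\nu$ be a finite measure on
$\mathcal Y\times\FF$. Suppose that $\int\cL_{Q(y)}\psi\,d\nu=0$ whenever $\psi$
and its derivative in $F$ are continuous. Then $Q(y)$ preserves $F$ for
$\nu$-almost every $(y,F)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:nil}]
Let $\phi_s(y,F)=(y,e^{sQ(y)}F)$. The hypothesis applied to $\psi\circ\phi_s$
shows that $\nu$ is invariant under this flow. So almost every point is
recurrent. The Pl\"ucker coordinates of $e^{sQ(y)}F^j$ are polynomials in $s$.
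Every orbit therefore converges as $s\to\infty$, and its limit is a fixed point.
A recurrent point must equal this limit.
\end{proof}

\section{Theory of weakly forced twist maps}\label{s:theory}

\subsection{The general result}

Consider a sequence of systems as in Section~\ref{s:info}, indexed by $n$, with
$M$ and $(E,\PP)$ fixed. The maps, the densities $\varrho_0$ and $\varrho_*$,
and the time $N$ may depend on $n$. So may the parameters $\ve>0$,
$\sigma\in(0,1]$, and $\delta>0$. We usually suppress the index, and all limits
refer to $n\to\infty$. Set
\[
\ka=(\sigma^2\ve)^{1/3}.
\]
Identify a fixed open subset of $M$ with $\TT^k\times U$, where
$U\subset\RR^l$ is open and $k+l=d$. We write its points as $x=(\theta,I)$, and
superscripts $\theta$ and $I$ denote components. Fix a compact set
$\cK\subset U$ and let
\[
Z_n=\TT^k\times\{I:\dist(I,\cK)\leqs3\delta\}.
\]
The hypotheses are as follows.

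\begin{enumerate}[\bfseries (G1)]
\item \textbf{Twist.} There are $C^1$ maps $\alpha_n:U\to\RR^k$ such that
$\alpha_n\to\alpha$ and $\sigma^{-1}D\alpha_n\to B$, uniformly on $U$. We set
$g_n(\theta,I)=(\theta+\alpha_n(I),I)$ and $g(\theta,I)=(\theta+\alpha(I),I)$.

\item \textbf{Weak forcing.} There are random vector fields $\xi_{n,\zeta}$ of
mean zero that converge to $\xi_\zeta$ in $L^2(\PP;C^1(\TT^k\times U))$. There
are events $G_n\subset E$ with $\PP(E\setminus G_n)=o(\ka)$ such that
\[
f_\zeta=g_n+\sqrt\ve\,\xi_{n,\zeta}+r_\zeta
\quad\text{on }Z_n\text{ for }\zeta\in G_n.
\]
Writing $\nn{r}^2=\EE[\sup_{Z_n}|r|^2;G_n]$, we have $\delta\to0$ and
\[
\ve=o(\ka\delta^2),\quad\nn{r}=o(\ka\delta),\quad\nn{Dr}=o(\ka),\quad
\nn{\partial_\theta r^I}=o(\ka^2/\sigma).
\]

\item \textbf{Nondegeneracy.} Let $S_\zeta=\partial_\theta\xi^I_\zeta$. Let
$\cS(x)$ be the smallest linear space of $l\times k$ matrices that contains
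$S_\zeta(g^jx)$ for all $j\geqs0$ and almost all $\zeta$. For every
$x=(\theta,I)\in\TT^k\times\cK$ there exists $S\in\cS(x)$ such that $B(I)S$ is
not nilpotent.

\item \textbf{Occupation of the tori.} We have $N\ka\to\infty$ and
\[
\liminf_{n\to\infty}\frac1N\sum_{t=0}^{N-1}\PP(x_t\in\TT^k\times\cK)>0.
\]

\item \textbf{Weak damping.} The integrability conditions of
Proposition~\ref{p:info} hold, and $b_N-d\,\EE\log|\det A_N|\leqs o(N\ka)$.
\end{enumerate}

\begin{theorem}\label{t:main}
If (G1)--(G5) hold, then
\[
\liminf_{n\to\infty}\frac{\EE\log\|A_N\|}{N\ka}>0.
\]
\end{theorem}

\begin{remark}
When $k=1$, condition (G3) says that the forcing changes the frequency by an
amount that depends on the phase. Condition (G2) covers white noise, Poisson
kicks, and periodic kicks of random size. It allows a remainder of size $O(\ve)$
in $C^1$, provided that $\ve=o(\ka\delta^2)$. It also allows a damping term of
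size $o(\ka)$ that depends only on $I$, provided that $\delta$ tends to zero
slowly enough. If $M$ is closed, the maps preserve volume, and $\cK$ has
positive measure, then (G4) and (G5) hold for large $N$ with
$\varrho_0=\varrho_*$ constant.
\end{remark}

\subsection{The magnified frame}

The relation $\ve=o(\ka\delta^2)$ implies $\ve=o(\ka)$, $\ka=o(\sigma)$, and
$\ka\to0$. Over $\TT^k\times U$ we represent a tangent vector
$(v^\theta,v^I)$ by $(v^\theta,(\sigma/\ka)v^I)\in\RR^d$. This identifies the
flags at each point with $\FF$. Define
\[
\hat B=\begin{pmatrix}0&B\\0&0\end{pmatrix},\qquad
\hat S=\begin{pmatrix}0&0\\S&0\end{pmatrix}.
\]
Since $\sigma\sqrt\ve/\ka=\sqrt\ka$, the derivative of $f_\zeta$ at $x\in Z_n$
in this frame is
\begin{equation}\label{e:D}
D=1+\sqrt\ka\,\hat S_\zeta(x)+Q,\qquad Q=\ka\hat B(I)+Q_1+Q_2.
\end{equation}
The matrix $Q_1$ collects the blocks
\[
\sqrt\ve\,\partial_\theta\xi_n^\theta,\quad
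\sqrt\ve\,\partial_I\xi_n^I,\quad
\frac\ka\sigma\sqrt\ve\,\partial_I\xi_n^\theta,\quad
\sqrt\ka\,(\partial_\theta\xi_n^I-S).
\]
It is defined for all $\zeta\in E$, it has mean zero, and its supremum over $x$
has $L^2$ norm $o(\sqrt\ka)$. The matrix $Q_2$ collects the blocks
\[
\partial_\theta r^\theta,\quad\partial_Ir^I,\quad
\frac\ka\sigma\partial_Ir^\theta,\quad
\frac\sigma\ka\partial_\theta r^I,\quad
\ka(\sigma^{-1}D\alpha_n-B),
\]
so $\nn{Q_2}=o(\ka)$.

Let $\Delta=f_\zeta-g_n$. We shrink $G_n$ so that for $\zeta\in G_n$,
\begin{equation}\label{e:small}
|\Delta|<\delta,\qquad\sqrt\ka\,|S_\zeta|<\tfrac14,\qquad|Q|<\tfrac14
\qquad\text{on }Z_n.
\end{equation}
By Chebyshev's inequality, this removes probability $o(\ka)$. For the middle
condition we use that the tails of the integrable variable $\sup|S_\zeta|^2$
have vanishing expectation.

Choose a smooth function $\chi=\chi_n(I)$ with values in $[0,1]$ that equals $1$
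on $\cK$, vanishes when $\dist(I,\cK)\geqs2\delta$, and has $j$-th derivatives
of size $O(\delta^{-j})$ for $j=1,2$. Extend it by zero to $M$. If
$\zeta\in G_n$, then
\begin{equation}\label{e:entry}
x\notin Z_n\ \Longrightarrow\ \chi(f_\zeta x)=0.
\end{equation}
To see this, note that the homotopy $g_n+s\Delta$, $0\leqs s\leqs1$, keeps the
boundary of $Z_n$ off the support of $\chi$. By degree theory, $f_\zeta(Z_n)$
contains this support. Now~\eqref{e:entry} follows from injectivity.

\begin{lemma}[One-step expansion]\label{l:step}
Let $\psi$ be a smooth function on $\TT^k\times\RR^l\times\FF$. Let $(x',F')$ be
the image of a point $(x,F)$ of the flag bundle under $f_\zeta$. Then
\[
(\chi\psi)(x',F')=\chi(x)\Bigl[\psi+\sqrt\ka\,\cL_{\hat S_\zeta(x)}\psi
+\ka\,\cL_{\hat B(I)}\psi+\frac\ka2\,\cL_{\hat S_\zeta(x)}^2\psi\Bigr](g_nx,F)+e,
\]
where $\EE|e|=o(\sqrt\ka)$ and $\EE e=o(\ka)$, uniformly in $(x,F)$.
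\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:step}]
The event $E\setminus G_n$ contributes $o(\ka)$ to $\EE|e|$. For the bounded
terms this is clear. For a term with $L^2$ norm $O(\sqrt\ka)$ it follows from
the Cauchy--Schwarz inequality, and for the last term in the bracket it follows
from the integrability of $\sup|S_\zeta|^2$. We therefore work on $G_n$. If
$x\notin Z_n$, then $e=0$ by~\eqref{e:entry}.

Let $x\in Z_n$ and $y=g_nx$, so that $\chi(y)=\chi(x)$. Taylor's theorem in the
base gives
\[
(\chi\psi)(x',F')=\chi(x)\psi(y,DF)+\partial_x(\chi\psi)(y,F)\,\Delta
+O\Bigl(\frac{|\Delta|^2}{\delta^2}+\frac{|\Delta|\,|D-1|}{\delta}\Bigr).
\]
We have $\nn{\Delta}/\delta=o(\sqrt\ka)$ and $\nn{D-1}=O(\sqrt\ka)$. The last
term thus has $L^1$ norm $o(\ka)$, and the middle term has $L^1$ norm
$o(\sqrt\ka)$. Since $\xi_n$ has mean zero on $E$, the mean of the middle term
on $G_n$ is
\[
O\bigl(\delta^{-1}\sqrt\ve\;\PP(E\setminus G_n)^{1/2}+\delta^{-1}\nn{r}\bigr)
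=o(\ka).
\]

It remains to expand $\psi(y,DF)$. Because $\hat S^2=0$, we have
$1+\sqrt\ka\,\hat S=e^{\sqrt\ka\hat S}$. By~\eqref{e:D} and~\eqref{e:small},
\[
\psi(y,DF)=\psi(y,e^{\sqrt\ka\hat S}F)+\cL_Q\psi(y,F)
+O\bigl(|Q|^2+\sqrt\ka\,|S|\,|Q|\bigr).
\]
The error has $L^1$ norm $o(\ka)$, because $\nn{Q}=o(\sqrt\ka)$. The term
$\cL_{Q_1+Q_2}\psi$ has $L^1$ norm $o(\sqrt\ka)$, and its mean on $G_n$ is
$o(\ka)$ because $\EE Q_1=0$. Finally,
\[
\psi(y,e^{\sqrt\ka\hat S}F)
=\Bigl[\psi+\sqrt\ka\,\cL_{\hat S}\psi+\frac\ka2\cL_{\hat S}^2\psi\Bigr](y,F)
+O\bigl(\ka|S|^2\min\{1,\sqrt\ka\,|S|\}\bigr).
\]
This error has $L^1$ norm $o(\ka)$ by dominated convergence. Every estimate uses
only suprema over $x$, so all are uniform.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

Suppose that the conclusion fails. Pass to a subsequence along which
$\EE\log\|A_N\|\leqs o(N\ka)$. By~\eqref{e:flag} and (G5),
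\begin{equation}\label{e:noinfo}
\frac1N\sum_{t=1}^N\Inf(\zeta_t;\hat x_t)=o(\ka).
\end{equation}
Let $\nu_n$ be the average of the laws of $\hat x_0,\dots,\hat x_{N-1}$. View
$\chi\nu_n$ as a measure on $\TT^k\times U\times\FF$ by means of the magnified
frame. Along a further subsequence it converges weakly to a measure $\nu$ on
$\TT^k\times\cK\times\FF$. By (G4), $\nu\neq0$. For smooth $\psi$, a telescoping
sum gives
\begin{equation}\label{e:stat}
\int\bigl[\EE(\chi\psi)(x',F')-(\chi\psi)(x,F)\bigr]\,d\nu_n=O(1/N)=o(\ka).
\end{equation}
Insert Lemma~\ref{l:step} and let $n\to\infty$. We find that $\nu$ is invariant
under $(x,F)\mapsto(gx,F)$.

\emph{The forcing preserves the flag.} Let $\varphi$ be a bounded function on
$E$ with mean zero, and set $S^\varphi(x)=\EE[\varphi(\zeta)S_\zeta(x)]$. The
sample $\zeta_t$ is independent of $\hat x_{t-1}$. When we multiply the
expansion in Lemma~\ref{l:step} by $\varphi(\zeta_t)$ and average, the leading
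term therefore drops out:
\[
\frac1N\sum_{t=1}^N\EE\,\varphi(\zeta_t)(\chi\psi)(\hat x_t)
=\sqrt\ka\int\chi(x)\bigl(\cL_{\hat S^\varphi(x)}\psi\bigr)(g_nx,F)\,d\nu_n
+o(\sqrt\ka).
\]
The left side is $o(\sqrt\ka)$ by~\eqref{e:pinsker} and~\eqref{e:noinfo}. Hence
\[
\int\bigl(\cL_{\hat S^\varphi(x)}\psi\bigr)(gx,F)\,d\nu=0.
\]
By approximation, this holds whenever $\psi$ and its derivative in $F$ are
continuous. We may then replace $\psi(x,F)$ by $\psi(g^{-1}x,F)$.
Lemma~\ref{l:nil} shows that $\hat S^\varphi(x)$ preserves $F$ for $\nu$-almost
every $(x,F)$.

Take $\varphi=1_{E'}-\PP(E')$, where $E'$ runs through a countable algebra that
generates the measurable sets. Since $\EE S_\zeta=0$, we have
$S^\varphi(x)=\EE[S_\zeta(x);E']$. For each $x$, these matrices span the
smallest linear space that contains $S_\zeta(x)$ almost surely. The matrices
that preserve a given flag form a linear space. Using also the invariance of
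$\nu$ under $g$, we conclude that
\begin{equation}\label{e:Sfix}
\text{for $\nu$-almost every $(x,F)$, every $\hat S$ with $S\in\cS(x)$
preserves $F$.}
\end{equation}

\emph{The twist preserves the flag.} Now let $\psi$ be independent of $\theta$,
so that $\psi(g_nx,F)=\psi(x,F)$. Insert Lemma~\ref{l:step}
into~\eqref{e:stat}. The term of order $\sqrt\ka$ has mean zero. Dividing by
$\ka$ and letting $n\to\infty$ gives
\[
\int\Bigl[\cL_{\hat B(I)}\psi+\frac12\EE\,\cL_{\hat S_\zeta(x)}^2\psi\Bigr]d\nu=0.
\]
By~\eqref{e:Sfix}, for $\nu$-almost every $(x,F)$ the vector field
$\cL_{\hat S_\zeta(x)}$ vanishes at $F$ for almost every $\zeta$. So the second
term vanishes. Apply Lemma~\ref{l:nil} to the projection of $\nu$ to
$\cK\times\FF$. It shows that $\hat B(I)$ preserves $F$ for $\nu$-almost every
$(x,F)$.

\emph{Conclusion.} Since $\nu\neq0$, there exist $x=(\theta,I)\in\TT^k\times\cK$
and a flag $F$ that is preserved by $\hat B(I)$ and by $\hat S$ for every
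$S\in\cS(x)$. These matrices are nilpotent, so they are strictly triangular in a
basis adapted to $F$. The product
\[
\hat B(I)\hat S=\begin{pmatrix}B(I)S&0\\0&0\end{pmatrix}
\]
is then nilpotent for every $S\in\cS(x)$. This contradicts (G3). \qed

\section{Proofs of Theorems~\ref{t:hopf}--\ref{t:lang}}\label{s:proofs}

\subsection{Networks: proof of Theorem~\ref{t:net}}

Let $\Phi$ be the time-one map of~\eqref{e:net} and let
$f_\zeta(z)=\Phi(z+\sqrt\mu\,\zeta)$. In this subsection $c$ and $C$ do not
depend on $\mu$, $\sigma$, or the initial law.

Fix an integer $j\geqs1$. Along the flow,
$\frac d{dt}|z|^{2j}\leqs\mu(C-c|z|^{2j})$. The case $j=1$ shows that, for fixed
$\mu$, every sufficiently large ball is mapped into itself by all $f_\zeta$.
Since the kicks are bounded and have mean zero,
\[
\EE|z+\sqrt\mu\,\zeta|^{2j}\leqs|z|^{2j}+C\mu(1+|z|^{2j-2}).
\]
Combining the two estimates gives
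$\EE|x_{t+1}|^{2j}\leqs e^{-c\mu}\EE|x_t|^{2j}+C\mu$. The first term
in~\eqref{e:net} has zero divergence, and $DX$ grows polynomially. Hence, for
every bounded initial law and all sufficiently large $N$,
\begin{equation}\label{e:mom}
\frac1N\sum_{t=0}^{N-1}\EE|x_t|^2\leqs C,\qquad
\bigl|\EE\log|\det A_N|\bigr|\leqs C\mu N.
\end{equation}

We claim that there exist $K,c>0$ with the following property. If
$K\mu\leqs\sigma\leqs1$ and $x_0$ is uniformly distributed on a bounded set of
positive measure, then
\begin{equation}\label{e:claim}
\limsup_{N\to\infty}\frac1N\EE\log\|A_N\|\geqs c\ka,
\qquad\ka=(\sigma^2\mu)^{1/3}.
\end{equation}
If not, there is a sequence of such systems with $\mu/\sigma\to0$ for which the
left side is at most $\ka/n$. We may assume that
$\sigma\to\sigma_\infty\in[0,1]$. Let $\varrho_*$ be the uniform density on a
ball that contains all the orbits. Then $b_N$ does not depend on $N$. For each
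$n$ choose $N\geqs n/\ka$ so large that~\eqref{e:mom} holds, $b_N\leqs\mu N$,
and $\EE\log\|A_N\|\leqs2N\ka/n$. We obtain a contradiction by verifying
(G1)--(G5) with $\ve=\mu$. Since $\mu/\ka=(\mu/\sigma)^{2/3}\to0$, condition
(G5) holds.

\emph{Verification of (G4).} Let $\varpi_n$ be the average of the laws of
$x_0,\dots,x_{N-1}$. By~\eqref{e:mom} we may assume that $\varpi_n$ converges
weakly to a probability measure $\varpi$. Fix $j$. Let $\varphi(\zeta)$ be the
real or imaginary part of the $j$-th coordinate of $\zeta$, chosen not to vanish
identically. Then $u=\EE[\varphi(\zeta)\zeta]$ has $u_j\neq0$. For smooth
compactly supported $\psi$,
\[
\frac1N\sum_{t=1}^N\EE\,\varphi(\zeta_t)\psi(x_{t-1}+\sqrt\mu\,\zeta_t)
=\sqrt\mu\int\partial_u\psi\,d\varpi_n+O_\psi(\mu).
\]
The point $x_{t-1}+\sqrt\mu\,\zeta_t=\Phi^{-1}(x_t)$ is a function of $x_t$.
By~\eqref{e:base}, \eqref{e:pinsker}, and~\eqref{e:mom}, the left side is at
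most $C\|\psi\|_\infty\sqrt\mu$ in absolute value. Therefore
$|\int\partial_u\psi\,d\varpi|\leqs C\|\psi\|_\infty$. It follows that the
translate of $\varpi$ by $su$ depends continuously on $s$ in total variation.
A set $\{|z_j|=\text{constant}\}$ meets each line parallel to $u$ in at most two
points. By Fubini's theorem, it is null for almost all of these translates, and
by continuity it is null for $\varpi$.

Write $z_j=\sqrt{2I_j}\,e^{i\theta_j}$. By what we have shown, $\varpi$ gives
full measure to the open set on which every $I_j>0$ and
$\omega_1+2\sigma_\infty\beta_1I_1\notin\pi\ZZ$. Here we use
$\omega_1\notin\pi\ZZ$ if $\sigma_\infty=0$. Choose a closed ball $\cK$ of such
actions for which the interior of $\TT^m\times\cK$ has positive
$\varpi$-measure. Then (G4) holds. Let $U$ be a small neighborhood of $\cK$.

\emph{Verification of (G1) and (G2).} Set
$\alpha_n(I)=(\omega_j+2\sigma\beta_jI_j)_j$, so that
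$B=\operatorname{diag}(2\beta_j)$. Near $\TT^m\times\overline U$ we have
$\Phi=g_n+O(\mu)$ in $C^1$. The kick has the form
$x\mapsto x+\sqrt\mu\,\eta_\zeta(x)+O(\mu)$ in $C^1$, where $\eta_\zeta$ is the
constant vector field $\zeta$ written in the coordinates $(\theta,I)$. The map
$g_n$ is affine. Thus $f_\zeta$ has the form in (G2), with
$\xi_{n,\zeta}=Dg_n\,\eta_\zeta$ and $r=O(\mu)$ in $C^1$. We have
$\mu=o(\ka)$ and $\mu\sigma/\ka^2=(\mu/\sigma)^{1/3}\to0$. The required bounds
follow if $\delta\to0$ slowly enough.

\emph{Verification of (G3).} Let $\zeta^j$ denote the $j$-th coordinate of
$\zeta$. The $j$-th action component of $\xi_\zeta$ is
$\sqrt{2I_j}\,\re(e^{-i\theta_j}\zeta^j)$. Hence $BS_\zeta$ is diagonal, and its
first entry is $2\beta_1\sqrt{2I_1}\,\im(e^{-i\theta_1}\zeta^1)$. Suppose that
this entry vanishes almost surely at both $x$ and $gx$. The values of $\theta_1$
at these points do not differ by a multiple of $\pi$. So $\zeta^1$ lies on two
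distinct real lines through the origin, and $\zeta^1=0$ almost surely, contrary
to assumption. This proves (G3), and~\eqref{e:claim} follows.

\emph{The almost sure bound.} For bounded initial data, $\frac1N\log\|A_N\|$ is
uniformly bounded. Fatou's lemma and~\eqref{e:claim} give
$\EE\lambda\geqs c\ka$. Let $\bar\lambda(z)$ be the expectation of $\lambda$ for
the initial point $z$. The average of $\bar\lambda$ over every bounded set of
positive measure is at least $c\ka$. So $\bar\lambda\geqs c\ka$ outside a
Lebesgue null set. Preimages of null sets under the maps $f_\zeta$ are null, so
almost surely $\bar\lambda(x_t)\geqs c\ka$ for all $t$. The exponent does not
change when finitely many steps are discarded. Thus
$\bar\lambda(x_t)=\EE[\lambda\mid x_0,\zeta_1,\dots,\zeta_t]$, and this
martingale converges to $\lambda$ almost surely. Therefore $\lambda\geqs c\ka$
almost surely. \qed

\subsection{Degenerate Hopf bifurcation: proof of Theorem~\ref{t:hopf}}

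Set $u=\sqrt\mu\,z/a$ and $\sigma=|\beta|a^2/\mu$. In the variable $u$,
system~\eqref{e:hopf} takes the form~\eqref{e:net} with $m=1$, $\beta_1=\pm1$,
and $X(u)=(-1+i\gamma)u$. The kicks become $\sqrt\mu\,\zeta_t$, and
$\ka=(\sigma^2\mu)^{1/3}=(\beta^2a^4/\mu)^{1/3}$. The lower bound in~(2) is
therefore Theorem~\ref{t:net}.

For the upper bounds we integrate the flow. With
$\tau=(1-e^{-2\mu})/(2\mu)\leqs1$, we have
\[
\Phi(u)=e^{-\mu}e^{i\vartheta}u,\qquad
D\Phi(u)v=e^{-\mu}e^{i\vartheta}\bigl(v\pm2i\sigma\tau\re(\bar uv)\,u\bigr),
\]
where $\vartheta=\omega+\gamma\mu\pm\sigma\tau|u|^2$. Let $y_t$ be the position
just after the $t$-th kick. Then
\[
|y_{t+1}|^2=e^{-2\mu}|y_t|^2
+2\sqrt\mu\,\re\bigl(\overline{\Phi(y_t)}\,\zeta_{t+1}\bigr)+\mu|\zeta_{t+1}|^2.
\]
The middle terms are bounded martingale differences. By the strong law of large
numbers, almost surely
\begin{equation}\label{e:avg}
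\lim_{N\to\infty}\frac1N\sum_{t=1}^N|y_t|^2
=\frac{\mu\,\EE|\zeta|^2}{1-e^{-2\mu}}\leqs2\,\EE|\zeta|^2.
\end{equation}
Since $\|D\Phi(u)\|\leqs e^{-\mu}(1+2\sigma|u|^2)$, we get
$\lambda\leqs-\mu+4\sigma\EE|\zeta|^2$. This proves~(1).

For the upper bound in~(2), note that $\ka\leqs1$. Given a tangent vector $v$ at
$u$, set
\[
w=\frac\sigma\ka\re(\bar uv),\qquad\mathcal Q=|v|^2+w^2.
\]
The map $\Phi$ multiplies $w$ by $e^{-2\mu}$, and it increases $|v|$ by at most
$2\ka|u||w|$. It therefore multiplies $\mathcal Q$ by at most
$1+C\ka(1+|u|^2)$. A kick fixes $v$ and adds $\sqrt\ka\,\re(\bar\zeta v)$ to
$w$. It multiplies the conditional expectation of $\mathcal Q$ by at most
$1+C\ka$. Let $\mathcal Q_t$ be the value of $\mathcal Q$ just after the $t$-th
kick. For a suitable $C$, the sequence
\[
\mathcal Q_t\exp\Bigl(-C\ka\sum_{s<t}(1+|y_s|^2)\Bigr)
\]
is a nonnegative supermartingale, so it is almost surely bounded. Apply this to
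a basis of initial vectors and use~\eqref{e:avg}. We obtain $\lambda\leqs C\ka$.
\qed

\subsection{Langevin dynamics: proof of Theorem~\ref{t:lang}}

Let $E$ be Wiener space on $[0,1]$. For a path $\zeta=W$, let $f_\zeta$ be the
time-one map of~\eqref{e:lang}. The substitution
$\tilde p=p-\sqrt{2\ve}\,\Pi W$ turns~\eqref{e:lang} into an ordinary
differential equation. Along its solutions the function
$1+\frac12|\tilde p|^2+V(q)$ grows at most exponentially, because
$|\nabla V|\leqs C(1+V)$. So $f_\zeta$ is globally defined, smooth, and
injective.

If the theorem fails, there is a sequence $\ve\to0$ with
$\lambda(\ve)\leqs o(\ve^{1/3})$. Take
\[
\sigma=1,\qquad\ka=\ve^{1/3},\qquad\delta=\ve^{1/4},\qquad
\alpha_n=\nabla h,\qquad B=D^2h.
\]
After shrinking $U$, condition (G1) holds. Let $\varrho_0=\varrho_*$ be the
Gibbs density. Choose $N\geqs1/\ve$ so large that
$\EE\log\|A_N\|\leqs N(\lambda(\ve)+\ve)$. We verify the remaining hypotheses,
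which contradicts Theorem~\ref{t:main}.

By stationarity, $b_N=0$, and (G4) holds because $\TT^m\times\cK$ has positive
Gibbs measure. We have $\log\det A_N=-\ve|J|N$. The variables
$\log\|A_N^{\pm1}\|$ are bounded by $C\int_0^N(1+V(q_t))\,dt$, which is
integrable. This gives (G5).

The map $f_\zeta$ depends smoothly on the friction $\ve$ and on the continuous
path $\sqrt\ve\,W$. Let $G_n$ be the event that $\sqrt\ve\,\|W\|_\infty$ is less
than a small constant. Its complement has probability $o(\ve)$. Let $\phi^t$ be
the Hamiltonian flow. On $G_n$, Taylor's theorem gives
\[
f_\zeta=\phi^1+\sqrt\ve\,\xi_\zeta+O\bigl(\ve(1+\|W\|_\infty^2)\bigr)
\quad\text{in }C^1(\TT^m\times U),
\]
where
\[
\xi_\zeta(x)=\sqrt2\sum_{j\in J}\int_0^1
D\phi^{1-t}(\phi^tx)\,\frac{\partial}{\partial p_j}\,dW_j(t).
\]
This field has mean zero. By (H1), $\phi^1-g$ vanishes to infinite order on
$\TT^m\times\cK$. Its $C^1$ norm on $Z_n$ is thus smaller than any power of
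$\delta$. Hence $\nn{r}+\nn{Dr}=O(\ve)$. Since
\[
\ka\delta^2=\ve^{5/6},\qquad\ka\delta=\ve^{7/12},\qquad\ka^2=\ve^{2/3},
\]
condition (G2) holds.

It remains to verify (G3). Let $x=(\theta,I)\in\TT^m\times\cK$. On this torus
$D\phi^t$ preserves the action components of vectors. The field
$\partial/\partial p_j$ is the Hamiltonian vector field of $-q_j$, so its action
component is $\partial_\theta q_j$. Therefore
\[
S_\zeta(x)=\sqrt2\sum_{j\in J}\int_0^1
\partial_\theta^2q_j\bigl(\theta+t\nabla h(I),I\bigr)\,dW_j(t).
\]
A linear functional annihilates this Gaussian matrix almost surely only if it
annihilates every integrand. So $\cS(x)$ contains
$\partial_\theta^2q_j(\theta+t\nabla h(I),I)$ for all $t\geqs0$ and $j\in J$.
The orbit is dense in the torus. Hence $\cS(x)$ contains every value of
$\partial_\theta^2q_j(\cdot,I)$, and also the real and imaginary parts of its
Fourier coefficients. It follows that $\ell\ell^{\mathsf T}\in\cS(x)$ for every
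mode $\ell$ that occurs in some $q_j$ with $j\in J$.

If one of these modes has $\langle\ell,B\ell\rangle\neq0$, then
$S=\ell\ell^{\mathsf T}$ satisfies $\tr(BS)\neq0$. Otherwise (H2) provides two
modes with $\langle\ell,B\ell'\rangle\neq0$. In that case
$S=\ell\ell^{\mathsf T}+\ell'\ell'^{\mathsf T}$ satisfies
\[
\tr\bigl((BS)^2\bigr)=2\langle\ell,B\ell'\rangle^2\neq0.
\]
In both cases $BS$ is not nilpotent. This proves (G3).

Finally, let $J=\{1,\dots,m\}$. If a vector $e\neq0$ were orthogonal to all the
modes, then $q$ would be constant in the direction $e$ on the torus. So would
$p=\dot q=\partial_\theta q\,\nabla h(I)$. This is impossible, because
$(\theta,I)$ are coordinates. The modes therefore span $\RR^m$, and (H2) reduces
to $D^2h\neq0$. \qed

\end{document}
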